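\documentclass[11pt]{amsproc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=red]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\F}{\mathbb F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\cR}{\mathcal R}

\title{Almost all pinned distances, subfields and Wolff's exponent in finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Chapman, Erdo\u{g}an, Hart, Iosevich and Koh proved that $q^{4/3}$ points in $\F_q^2$ determine a positive proportion of the $q$ possible distances. The later improvements of this exponent concern prime fields. We show, for every odd $q$, that $q^{5/4+\epsilon}r^{1/4}$ points determine $(1-o(1))q$ distances from a single pin, where $r$ is the order of the largest subfield of index at least three. Consequently the exponent $\frac43$ can be lowered for almost all distances if and only if $q$ is not a cube, and it can then be replaced by any number greater than $\frac{21}{16}$.

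For $q=p^n$ with $n$ fixed we obtain an exponent which is at most $\frac97$ when $3\nmid n$. When $n\ge4$ is a power of two it equals $\frac54$, and this is best possible. The positive results extend to all even dimensions.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $q=p^n$ be a power of an odd prime. For $E\subset\F_q^d$ and $y\in E$, the distance set and the pinned distance set are
$$\Delta(E)=\{\|x-x'\|:x,x'\in E\},\qquad \Delta_y(E)=\{\|x-y\|:x\in E\},$$
where $\|x\|=x_1^2+\dots+x_d^2$. The Erd\H os--Falconer problem is to decide which sizes of $E$ force these sets to fill a positive proportion, or almost all, of $\F_q$. Iosevich and Rudnev (\cite{IR}) obtained the exponent $\frac{d+1}2$, which cannot be improved in odd dimensions (\cite{HIKR}).

In the plane, Chapman, Erdo\u{g}an, Hart, Iosevich and Koh (\cite{CEHIK}) reached the analog of Wolff's exponent for the Falconer problem. They proved that
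\begin{equation}\label{old}
|E|\ge q^{4/3}\quad\Longrightarrow\quad|\Delta(E)|\ge\Big(\frac1{1+\sqrt3}-o(1)\Big)q.
\end{equation}
Hanson, Lund and Roche-Newton (\cite{HLR}) obtained the same exponent for pinned distances. Zhang (\cite{Z}) and Pham, Shen and Xue (\cite{PSX}) extended it to $\frac d2+\frac13$ in even dimensions.

Much more is known when $q$ is prime. Murphy, Petridis, Pham, Rudnev and Stevens (\cite{MPPRS}) obtained the exponent $\frac54$ for pinned distances. For a positive proportion of unpinned distances, Pham, Shen, Tran and Xue (\cite{PSTX}) recently reached the exponent $\frac d2$ up to logarithmic factors. These arguments rest on Rudnev's point-plane theorem (\cite{R}) and on the Szemer\'edi--Trotter theorem of Lewko (\cite{L}; see also \cite{MX}). The useful range of both theorems is governed by $p$ and not by $q$. For non-prime fields we know of no exponent below $\frac43$ in the literature.

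Subfields are a real obstruction here. When $q$ is a cube there are sets of $q^{4/3}$ points which miss about half of the distances; examples of this kind are due to Murphy and Petridis (\cite{MP}). We show that cubes are the only orders for which $\frac43$ is the right exponent for almost all distances. In all other fields we lower the exponent in (\ref{old}) by an explicit amount, replace the constant by $1$, and obtain the distances from a single pin. For $q=p^4,p^8,p^{16},\dots$ with $p$ large we find the exact exponent.

The reduction of pinned distances to a count of reflections follows \cite{HLR} and \cite{MPPRS}, and the treatment of rich circles is taken from \cite{MPPRS}. In the spirit of Elekes and T\'oth (\cite{ET}), we reduce this count to a planar statement similar to Beck's theorem (\cite{B}). For that statement we use Lewko's polynomials with a slope variable, with vanishing conditions of the kind imposed in \cite{PSTX}. Our degrees may exceed the characteristic, so differentiation can fail. As in the theory of directions (\cite{BBBSS}), the failure singles out a power of $p$. The main new step is to show that the slopes at a typical rich point then satisfy an equation which forces their cross-ratios into a subfield. The subfield of index two is excluded by a further geometric argument.

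\section{Statement of Results}

Except in Theorem \ref{sharp}, $\|\cdot\|$ may be any non-degenerate quadratic form. A subfield has \emph{index} $m$ if its order is $q^{1/m}$.

\subsection{Wolff's exponent and subfields}
Let $r=r(q)$ be the order of the largest subfield of $\F_q$ of index at least $3$, and let $r=1$ if there is none.

\begin{theorem}\label{main}
Let $0<\epsilon<\frac16$ and let $q$ be sufficiently large in terms of $\epsilon$. For every $E\subset\F_q^2$, fewer than $q^{5/4+\epsilon}r^{1/4}$ points $y\in E$ satisfy
\begin{equation}\label{bad}
|\Delta_y(E)|\le(1-q^{-\epsilon/10})q.
\end{equation}
In particular, $|\Delta(E)|>(1-q^{-\epsilon/10})q$ whenever $|E|\ge q^{5/4+\epsilon}r^{1/4}$.
\end{theorem}

The theorem is uniform in $p$ and $n$. If $q$ is not a cube, then $r\le q^{1/4}$ and $|E|\ge q^{21/16+\epsilon}$ suffices. If $n$ is an odd prime, the exponent is $\frac54+\frac1{4n}$.

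\subsection{Extensions of fixed degree}
Define
$$\alpha(n)=\max\left(\Big\{\frac54\Big\}\cup\Big\{1+\frac{\lceil3m/4\rceil}{3m}:\ m\mid n,\ m\ge3\Big\}\right).$$
Thus $\alpha(n)=\frac43$ if $3\mid n$, and $\alpha(n)\le\frac97$ otherwise. If $n$ is a power of two, then $\alpha(n)=\frac54$.

\begin{theorem}\label{fixed}
Let $0<\epsilon<\frac16$ and let $q=p^n$, with $p$ sufficiently large in terms of $\epsilon$ and $n$. For every $E\subset\F_q^2$, fewer than $q^{\alpha(n)+\epsilon}$ points $y\in E$ satisfy (\ref{bad}).
\end{theorem}

\subsection{Sharpness}
The following is a simple extension of the construction in \cite{MP}.

\begin{theorem}\label{sharp}
Fix $m\ge3$ and let $q\to\infty$ through $m$-th powers. There is $E\subset\F_q^2$ with $|E|=q^{1+1/m}$ such that, for the form $x_1^2+x_2^2$,
$$|\Delta(E)|\le\Big(1-\frac1{m-1}+o(1)\Big)q.$$
\end{theorem}

Hence the exponent in Theorem \ref{main} is sharp for cubes, and the exponent in Theorem \ref{fixed} is sharp for $n=4,8,16,\dots$, with or without pins. The examples suggest that the true threshold for almost all distances is $q^{1+o(1)}r$ in every field. We do not prove this in the remaining cases. For prime $q$ our theorems give nothing beyond \cite{MPPRS}.

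\subsection{Even dimensions}

\begin{corollary}
Let $d$ be even and $E\subset\F_q^d$. Theorems \ref{main} and \ref{fixed} remain true if the bounds on the number of points satisfying (\ref{bad}) are multiplied by $Cq^{d/2-1}$, where $C$ is an absolute constant.
\end{corollary}

Indeed, let $F$ be the set of these points. By \cite[Theorem 1.1]{PSX} there are a non-degenerate form on $\F_q^2$, a set $A\subset\F_q^2$ with $|A|\ge c\min\{|F|q^{1-d/2},q^2\}$, and an injection $A\to F$ preserving all distances. Here $c>0$ is absolute. Every point of $A$ satisfies (\ref{bad}) with $A$ in place of $E$, so the planar theorems bound $|A|$.

\section{Notation and reflections}

Throughout, $q$ is large, $s=q^{1/2}$, and $K$ is the algebraic closure of $\F_q$. We write $X\lesssim Y$ for $X\le CY$, and $X\lessapprox Y$ for $X\le(\log q)^CY$. We write $X\approx Y$ if $X\lessapprox Y\lessapprox X$. Constants may depend on $\epsilon$, and also on $n$ when $n$ is said to be fixed. We put $\beta=3\alpha(n)-3\ge\frac34$.

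A line is \emph{isotropic} if the form vanishes on its direction. At most two such lines pass through a point. Every other affine line is the axis of a unique reflection. We regard axes as lines in the projective plane $\mathbb P^2(\F_q)$, and we identify a reflection with its axis. The following facts are elementary.

\begin{itemize}
\item[(R1)] Let $x\ne x'$. The points equidistant from $x$ and $x'$ form a line, their \emph{bisector}. If $\|x-x'\|\neq0$, it is the axis of the unique reflection taking $x$ to $x'$. Otherwise it is the isotropic line through $x$ and $x'$.
\item[(R2)] Let the axes of $\sigma\ne\sigma'$ meet at $c\in\mathbb P^2(\F_q)$. Then $\sigma'\sigma$ is a rotation whose only fixed point is $c$, or a non-zero translation orthogonal to the axes. In either case it determines $c$, its \emph{center}. If it takes $x$ to $x'\ne x$, then $c$ lies on the bisector of $x$ and $x'$.
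\item[(R3)] The map $\sigma'\sigma$ is determined by its values at two distinct points. It is also determined by its center and its value at one other point.
\end{itemize}

\section{Proof of Theorems \ref{main} and \ref{fixed} - Pinned distance sets}

We first bound the number of reflections which carry one segment of a given length to another. The theorems are deduced in the second subsection.

\subsection{Lemmas for the proof of Theorems \ref{main} and \ref{fixed}}

Fix $\epsilon>0$. A family $\cL$ of $W$ lines in $\mathbb P^2(\F_q)$ is called \emph{$\kappa_0$-clustered} if
\begin{itemize}
\item $\kappa_0\le q^{-\epsilon}\min\{W,q\}$;
\item no point lies on more than $q^{-\epsilon}W$ of the lines;
\item one can mark at most $\kappa_0$ points on each line so that at least $W^2/2$ ordered pairs $(\ell,\ell')$ of distinct lines meet at a marked point of $\ell$.
\end{itemize}
We say that $\cL$ is of \emph{Baer type} if $W\gtrapprox s$ and there are a subfamily $\cL_0$ of $\gtrapprox W$ lines and a set of points $\cC_0$ such that
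\begin{itemize}
\item[(B1)] every line of $\cL_0$ contains $\gtrapprox s$ points, each lying on $\gtrapprox W/s$ other lines of $\cL$;
\item[(B2)] every point outside $\cC_0$ lies on $\lessapprox1$ lines of $\cL_0$;
\item[(B3)] all but $\lessapprox q$ lines of $\mathbb P^2(\F_q)$ contain $\lessapprox1$ points of $\cC_0$.
\end{itemize}
The model is the family of lines of a subplane $\mathbb P^2(\F_s)$. The proofs of the next two lemmas are postponed to the last two sections.

\begin{lemma}\label{beck}
If $\cL$ is $\kappa_0$-clustered, then $W\lessapprox r\kappa_0$ or $\cL$ is of Baer type.
\end{lemma}

\begin{lemma}\label{beckfixed}
Let $n$ be fixed and $\kappa_0\le q^{3/4-\epsilon}$. If $\cL$ is $\kappa_0$-clustered, then $W\lessapprox q^\beta$ or $\cL$ is of Baer type.
\end{lemma}

Now let $E\subset\F_q^2$ have $N$ points, and let $\cR$ be any set of reflections. Put
$$\nu_x(t)=|\{z\in E:\|x-z\|=t\}|,\qquad S_t=\{(x,z)\in E^2:\|x-z\|=t\}.$$
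Reflections act on pairs of points. For $t\ne0$ let $I_t$ be the number of $(v,\sigma)\in S_t\times\cR$ with $\sigma v\in S_t$. For $v\in S_t$ let $\mu^*(v)$ be the largest number of reflections $\sigma\in\cR$ with $\sigma v\in S_t$ whose axes pass through one point of $\mathbb P^2(\F_q)$.

\begin{lemma}\label{segments}
For $t\ne0$ we have $I_t\le q^{5\epsilon}Y$, where
$$Y=\sum_{v\in S_t}\mu^*(v)+\frac{N|S_t|}s+s\sum_{x\in E}\nu_x(t)^2+R_t$$
and $R_t=r^{1/2}|S_t|^{3/2}+q^{-1}|S_t|^2$. If $n$ is fixed, the same holds with $R_t=q^\beta|S_t|+q^{-3/4}|S_t|^2$.
\end{lemma}

\begin{proof}
Write $S=S_t$ and $I=I_t$, and suppose that $I>q^{5\epsilon}Y$.

Split $S$ into $O(\log q)$ classes of the form $\{(x,z)\in S:F\le\nu_x(t)<2F\}$. Two classes $A,B$, possibly equal, have $\gtrapprox I$ pairs $(a,\sigma)\in A\times\cR$ with $\sigma a\in B$. By symmetry we may assume that their parameters satisfy $F_A\le F_B$. Regard these pairs as the edges of a bipartite graph on disjoint copies of $A$ and $B$. Repeatedly delete vertices whose degree is less than a quarter of the original average on their side. This leaves $J\gtrapprox I$ edges. All degrees are now at least some $w\gtrapprox I/|S|$, and the degrees in $B$ are $\gtrapprox I/|B|$.

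For a vertex $v$, let $\cL_v$ be the set of reflections on the edges at $v$. Let $\mu(v,c)$ be the number of them whose axes contain $c$. Then
\begin{equation}\label{axis}
\sum_{c\in\sigma}(\mu(v,c)-1)=\deg v-1\qquad(\sigma\in\cL_v).
\end{equation}
Put $\kappa_0=q^{2\epsilon}|S|/w$. The two choices of $R_t$ give, respectively,
\begin{align}
&w\gtrapprox q^{8\epsilon}r\kappa_0,\qquad\kappa_0\lessapprox q^{1-3\epsilon};\label{range1}\\
&w\gtrapprox q^{8\epsilon}\kappa_0,\qquad\kappa_0\lessapprox q^{3/4-3\epsilon},\qquad w\gtrapprox q^{\beta+5\epsilon}.\label{range2}
\end{align}
Here we used that $R_t\ge|S|^{3/2}$ in both cases.

\emph{Most of the families $\cL_v$ are clustered.} For $\sigma\in\cL_v$, put $u=\sigma v$ and mark the points $c\in\sigma$ with $\mu(u,c)\ge1+(\deg u)/\kappa_0$. By (\ref{axis}) there are at most $\kappa_0$ of them. Consider the triples $(v,\sigma,\sigma')$ in which $\sigma\ne\sigma'$ belong to $\cL_v$ and meet at an unmarked point $c$ of $\sigma$. By (R3) and (R2), the vertices $u=\sigma v$ and $u'=\sigma'v$ determine $\sigma'\sigma$ and $c$. The triple is then determined by $\sigma$, for which there are at most $\mu(u,c)\le2(\deg u)/\kappa_0$ choices. The number of such triples is therefore at most
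$$4J|S|/\kappa_0=4q^{-2\epsilon}wJ.$$
Call $v$ \emph{good} if it is the first entry of at most $q^{-\epsilon}(\deg v)^2$ of these triples and $\mu^*(v)\le q^{-2\epsilon}\deg v$. The degrees of the other vertices sum to at most $4q^{-\epsilon}J+2q^{2\epsilon}Y\lesssim q^{-\epsilon}J$.

If $v$ is good, every subfamily of $\cL_v$ of size $\gtrapprox\deg v$ is $\kappa_0$-clustered. By (\ref{range1}) and Lemma \ref{beck}, or by (\ref{range2}) and Lemma \ref{beckfixed}, it is of Baer type.

\emph{Baer type cannot occur at both ends of the edges.} Apply (B1) to $\cL_b$ for every good $b\in B$. This gives $\gtrapprox J$ edges $(a,\sigma)$ such that $\sigma$ contains $\gtrapprox s$ points $c$ with
\begin{equation}\label{many}
\mu(\sigma a,c)-1\gtrapprox\frac I{s|B|}.
\end{equation}
Some good vertex $a=(x,z)\in A$ lies on $\gtrapprox\deg a$ of these edges. Their reflections form a family of Baer type; let $\cL_0$ and $\cC_0$ be the associated sets. Note that $\deg a\gtrapprox s$. For each $\sigma\in\cL_0$, (\ref{axis}) shows that at least half of the points in (\ref{many}) also satisfy
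\begin{equation}\label{few}
\mu(a,c)\lessapprox(\deg a)/s.
\end{equation}
So there are $\gtrapprox(\deg a)I/|B|$ paths
$$a,\quad\sigma a,\quad a'=\sigma'\sigma a$$
such that $\sigma\in\cL_0$, $\sigma'\ne\sigma$, and the center $c$ of $\sigma'\sigma$ satisfies (\ref{few}).

The endpoint $a'=(x',z')\in A$ determines $c$. If $c\notin\cC_0$, then $a'$ is reached by $\lessapprox1$ of these paths, by (B2). Otherwise it is reached by $\lessapprox(\deg a)/s$ of them. We count the endpoints with $c\in\cC_0$. By (R1) there are $\lessapprox q$ points $x'$ for which $\|x-x'\|=0$ or the bisector of $x$ and $x'$ is one of the exceptions in (B3). Each of them occurs in at most $2F_A$ endpoints. For any other $x'\in E$ there are $\lessapprox1$ possible centers, by (R2) and (B3), and each center determines $a'$, by (R3). Hence
$$\frac{(\deg a)I}{|B|}\lessapprox|S|+\frac{\deg a}s\,(N+qF_A).$$
The left side is $\gtrapprox I^2/|S|^2\ge q^{10\epsilon}|S|$, so the first term on the right can be dropped. We obtain
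$$I\lessapprox N|B|/s+s|B|F_B\le Y,$$
a contradiction.
\end{proof}

\subsection{The complete proof of Theorems \ref{main} and \ref{fixed}}

Put $\eta=q^{-\epsilon/10}$. Let $N=\lceil q^{5/4+\epsilon}r^{1/4}\rceil$ for Theorem \ref{main}, and $N=\lceil q^{\alpha(n)+\epsilon}\rceil$ for Theorem \ref{fixed}. Then $q^{5/4+\epsilon}\le N\le q^{3/2}$. Suppose that $N$ points satisfy (\ref{bad}), and replace $E$ by the set of these points. Now (\ref{bad}) holds for every $y\in E$. Let $T$ be the number of triples $(y,x,x')\in E^3$ with $\|x-y\|=\|x'-y\|$. By Cauchy--Schwarz,
\begin{equation}\label{T}
T=\sum_{y\in E}\sum_t\nu_y(t)^2\ge(1+\eta)\frac{N^3}q,\qquad\sum_t|S_t|^2\le NT.
\end{equation}

\emph{Lines.} Every line $\ell$ contains at most $M=4q^2/(\eta N)$ points of $E$ (compare \cite[Section 4]{PSX}). To see this, let $E'=E\setminus\ell$ and $N'=|E'|\ge N/2$. For $x,x'\in E'$ the equation $\|x-y\|=\|x'-y\|$ is linear in $y\in\ell$. Given $x$, it holds identically for at most two points $x'$. So it has at most $N'^2+2qN'$ solutions $(y,x,x')$. Every $y\in\ell$ contributes at least $N'^2/q$ solutions, and every $y\in E\cap\ell$ contributes at least $(1+\eta)N'^2/q$. The claim follows.

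By (R1), the triples with $\|x-x'\|=0$ contribute at most $N^2+2NM^2\le\eta N^3/(4q)$ to $T$.

\emph{Circles.} Call a circle of non-zero radius \emph{rich} if it contains more than $3\sqrt N$ points of $E$. Two such circles share at most two points, so any $j$ of them have at most $N+j(j-1)$ incidences with $E$. Taking $j=\lceil\sqrt N\rceil$ shows that there are fewer than $\sqrt N$ rich circles. They therefore have at most $2N$ incidences in all. If $E_c$ denotes the set of points of $E$ on rich circles with center $c$, then $\sum_c|E_c|\le2N$.

Let $\cR$ consist of the reflections whose axes avoid every $c$ with $|E_c|>16q/\eta$. There are at most $\eta N/(8q)$ such points $c$. For each of them, at most $2N^2$ of the remaining triples have $c$ on the bisector of $x$ and $x'$, because either $y=c$ or $y$ and $x$ determine $x'$. These triples contribute at most $\eta N^3/(4q)$ to $T$.

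We next estimate $\mu^*(v)$ for $v=(x,z)\in S_t$. Distinct reflections through a point $c\ne x$ take $x$ to distinct points. These images lie on a line if $c$ is at infinity, on two lines if $\|x-c\|=0$, and otherwise on the circle through $x$ with center $c$. The same is true for $z$. Hence
$$\mu^*(v)\le2M+3\sqrt N+\nu_x(t)+\nu_z(t),$$
unless $x,z\in E_c$ for some $c$ with $|E_c|\le16q/\eta$. There are at most $32qN/\eta$ such exceptional pairs, and always $\mu^*(v)\le q+1$. Since $sT\ge N^3/s\ge\max\{q^2N,N^{5/2}\}$, it follows that
\begin{equation}\label{mustar}
\sum_{t\ne0}\sum_{v\in S_t}\mu^*(v)\lesssim\frac{q^2N}\eta+N^{5/2}+T\lesssim\frac{sT}\eta.
\end{equation}

\emph{The main count.} Let $i(\ell)=|E\cap\ell|$. Counting pairs of points gives $\sum_\ell(i(\ell)-N/q)^2\le qN$, where the sum is over all affine lines. Let $\omega(\sigma)$ be the number of $x\in E$ with $x\ne\sigma x\in E$, so that $\sum_\sigma\omega(\sigma)\le N^2$. By (\ref{T}) and the two estimates for discarded triples,
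$$\frac{\eta T}4\le T-\Big(1+\frac\eta2\Big)\frac{N^3}q\le\sum_{\sigma\in\cR}\Big(i(\sigma)-\frac Nq\Big)\omega(\sigma)\le\Big(qN\sum_{\sigma\in\cR}\omega(\sigma)^2\Big)^{1/2}.$$
The last sum counts triples $(x,z,\sigma)$. At most $N+2NM$ pairs $(x,z)$ have $\|x-z\|=0$, and each of them occurs with at most $N$ reflections. The other triples are counted by the $I_t$. Apply Lemma \ref{segments} with $\epsilon/10$ in place of $\epsilon$, and use (\ref{mustar}). This gives
\begin{equation}\label{final}
q^{-4\epsilon/5}\lesssim\frac{qN}{T^2}\Big(sT+\sum_{t\ne0}R_t\Big).
\end{equation}

For Theorem \ref{main}, Cauchy--Schwarz and (\ref{T}) give $\sum R_t\le r^{1/2}N^{3/2}T^{1/2}+NT/q$. As $N/q\le s$ and $T\ge N^3/q$, the right side of (\ref{final}) is
$$\lesssim\frac{q^{5/2}r^{1/2}}{N^2}\le q^{-2\epsilon}.$$
For Theorem \ref{fixed} we have $\sum R_t\le q^\beta N^2+q^{-3/4}NT$, and the right side of (\ref{final}) is at most
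$$\frac{q^{5/2}}{N^2}+\frac{q^{3\alpha(n)}}{N^3}+\frac{q^{5/4}}N\lesssim q^{-\epsilon}.$$
In both cases (\ref{final}) fails for large $q$. This proves the two theorems.

\section{Proof of Theorem \ref{sharp} - Sharpness}

Write $q=\rho^m$ and $\F_q=\F_\rho(\theta)$. Identify $\F_q$ with the polynomials in $\theta$ over $\F_\rho$ of degree less than $m$, and let $V_j$ consist of those of degree less than $j$. Both sets below are additive groups of order $\rho^{m+1}$.

If $q\equiv1\pmod4$, the form is equivalent to $x_1x_2$. In these coordinates take $E=V_2\times V_{m-1}$. No irreducible polynomial of degree $m-1$ is a distance, and there are $(\frac1{m-1}+o(1))q$ such polynomials.

If $q\equiv3\pmod4$, then $m$ is odd and $-1$ is not a square in $\F_\rho$. Take $E=V_{(m+1)/2}\times V_{(m+1)/2}$. A root of $f^2+g^2$ in $\F_\rho$ is a root of both $f$ and $g$, so no distance has a simple root in $\F_\rho$. By inclusion-exclusion, at least
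$$\rho(\rho^{m-1}-\rho^{m-2})-\binom\rho2\rho^{m-2}=\Big(\frac12+o(1)\Big)q$$
polynomials of degree less than $m$ do have one. This completes the proof.

\section{Proof of Lemma \ref{beck}: rich points and the Frobenius map}

Subfields enter through the following observation.

\begin{lemma}\label{frob}
Let $e,k\ge1$ be integers, let $e<p^a<q$, and let $\varphi\in K(z)$ have degree at most $e$. Let $Z$ be the set of $z\in\F_q$ with $z^{p^a}=\varphi(z)$. Then either $|Z|\le2e^kq^{1/k}$, or $|Z|\le p^{\gcd(a-i,n)}+1$ for some $i\ge0$ with $p^i\le e$.
\end{lemma}

\begin{proof}
Iterating the equation gives $z^{p^{ja}}=\varphi_j(z)$ on $Z$. Here $\varphi_j$ is $\varphi$ followed by $j-1$ of its Frobenius conjugates, so $\deg\varphi_j\le e^j$. By Dirichlet's theorem there are $1\le j\le k$ and $|h|\le n/k$ with $ja\equiv h\pmod n$. Thus the points of $Z$ satisfy
$$z^{p^h}=\varphi_j(z)\quad\text{if }h\ge0,\qquad z=\varphi_j(z)^{p^{-h}}\quad\text{if }h<0.$$
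If this is not an identity of rational functions, it has at most $2e^kq^{1/k}$ solutions. If it is an identity, then $\varphi$ is injective on $\mathbb P^1(K)$, so it is a fractional linear function of $z^{p^i}$ with $p^i=\deg\varphi$. The cross-ratio $\lambda\in\F_q$ of any four points of $Z$ then satisfies $\lambda^{p^a}=\lambda^{p^i}$. Hence it lies in the subfield of order $p^{\gcd(a-i,n)}$, and the bound follows.
\end{proof}

\subsection{Pigeonholing and interpolation}\label{interp}
Let $\cL$ be $\kappa_0$-clustered. The marked points lying on fewer than $W/(4\kappa_0)$ lines account for at most $W^2/4$ pairs. So at least $W^2/4$ pairs meet at points lying on at least $W/(4\kappa_0)$ lines. By averaging, we can choose affine coordinates over $\F_q$ so that half of these pairs consist of non-vertical lines meeting at a finite point. By dyadic pigeonholing, $\gtrapprox W^2$ of those pairs meet in a set $\cC\subset\F_q^2$ whose points each lie on between $\mu$ and $2\mu$ lines of $\cL$, where $\mu\ge W/(4\kappa_0)$. With $\kappa=W/\mu$ we have
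\begin{equation}\label{sizes}
q^\epsilon\le\kappa\le4\kappa_0\le4q^{1-\epsilon},\qquad\mu\ge q^\epsilon/4,\qquad|\cC|\le2\kappa^2.
\end{equation}
The non-vertical lines of $\cL$ have $\gtrapprox W\kappa$ incidences with $\cC$, and each has at most $2\kappa$. So there are $1\le\Lambda\lessapprox1$ and a subfamily $\cL_1$ of $\gtrapprox W$ non-vertical lines, each containing at least $\kappa/\Lambda$ points of $\cC$.

Call the line $y=z_0x+b_0$ a \emph{solution} of $P\in K[x,y,z]$ if $P(x,z_0x+b_0,z_0)$ is the zero polynomial in $x$. Suppose that for each $1\le D\le q$ we are given a space $\mathcal P_D\subset K[x,y]$ of polynomials of degree at most $D$, with $\dim\mathcal P_D\gtrsim D^2$. Choose an integer $e$ of the size of a large constant times $\Lambda^2$, and an integer $D$ comparable to $\kappa\sqrt e$, so that
\begin{equation}\label{eD}
e\lessapprox1,\qquad D\approx\kappa,\qquad\dim\mathcal P_D\ge4e\kappa^2,\qquad D<e\kappa/\Lambda.
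\end{equation}
We look for $P=\sum_{i=0}^ez^iP_i$, with $P_i\in\mathcal P_D$, such that
$$u^e\mid P(c_1+u,c_2+zu,z)\qquad\text{for every }(c_1,c_2)\in\cC.$$
The coefficient of $u^j$ has degree at most $e+j$ in $z$. So these are at most $2e^2|\cC|\le4e^2\kappa^2$ linear conditions, and a non-zero $P$ exists. Its restriction to a line of $\cL_1$ has at least $e\kappa/\Lambda>D$ zeros, counted with multiplicity. Hence \emph{every line of $\cL_1$ is a solution of $P$}.

In the rest of this section $\mathcal P_D$ is the space of all polynomials of degree at most $D$. We shall prove that
\begin{equation}\label{dich}
\mu\lessapprox r\quad\text{or}\quad\cL\text{ is of Baer type}.
\end{equation}
Since $W=\mu\kappa\le4\mu\kappa_0$, this implies Lemma \ref{beck}.

\subsection{The Frobenius gap}
The irreducible factors of $P$ which do not involve $z$ have at most $D$ solutions in total, and there are at most $e$ other factors. So some irreducible factor $G$, involving $z$, has a set $\cL_0\subset\cL_1$ of $\gtrapprox W$ solutions. We shall use the following bound twice.
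\begin{itemize}
\item[($*$)] If $G\nmid G'$, and $G'$ has degree at most $D$ in $(x,y)$ and at most $e'$ in $z$, then $G$ and $G'$ have at most $D(e+e')$ common solutions.
\end{itemize}
Indeed, their resultant in $z$ is a non-zero polynomial of degree at most $D(e+e')$ which vanishes on each such line.

Put $b=y-zx$, so that $K[x,y,z]=K[x,z,b]$. The total degree of a polynomial $g(z,b)$ equals the degree in $z$ of $g(z,y-zx)$. Suppose that $G\in K[z,b]$. Then its solutions lie on an irreducible curve of degree at most $e$ in the dual plane. So every point, with at most one exception, lies on at most $e$ solutions. Counting incidences between $\cL_0$ and $\cC$ gives $W\kappa\lessapprox\kappa^2+W$, contrary to (\ref{sizes}).

There is therefore a largest power $Q=p^a$ with $G\in K[x^Q,z,b]$, and $Q\le D<q$. We claim that
\begin{equation}\label{shape}
G=\sum_{i,j}x^{Qi}y^{Qj}g_{ij}(z,b),\qquad\deg g_{ij}\le e.
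\end{equation}
Write $G=\sum x^{Qi}y^{Qj}g_{ij}(x,y,z)$, with $g_{ij}$ of degree less than $Q$ in each of $x$ and $y$. The substitution $(x,y,z)\mapsto(x+u,y+zu,z)$ fixes $G$, $x^Q$ and $y^Q$ modulo $u^Q$, and it preserves these degree bounds. So it fixes every $g=g_{ij}$ modulo $u^Q$. The polynomial $h=g-g(0,y-zx,z)$ is also fixed modulo $u^Q$, and it vanishes when $x=0$. Hence $u^Q$ divides $h(u,y+zu,z)$, and so it divides $h(u,y,z)$. But $h$ has degree less than $Q$ in $x$, so $h=0$. This proves (\ref{shape}).

By (\ref{shape}), the coefficient of $u^Q$ in $G(x+u,y+zu,z)$ is $G_1+z^QG_2$, where
$$G_1=\sum i\,x^{Q(i-1)}y^{Qj}g_{ij},\qquad G_2=\sum j\,x^{Qi}y^{Q(j-1)}g_{ij}.$$
As polynomials in $x,y,z$, both have degree at most $e$ in $z$, and smaller degree in $(x,y)$ than $G$. The maximality of $Q$ gives $G_1+z^QG_2\ne0$. Every solution of $G$ is a solution of $G_1+z^QG_2$. By ($*$),
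\begin{equation}\label{solutions}
G\text{ has at most }D(2e+Q)\text{ solutions}.
\end{equation}
Since $|\cL_0|\gtrapprox\mu\kappa$, it follows that $Q\gtrapprox\mu$. In particular $Q>e$.

Let $G'$ be one of $G_1,G_2$ which is non-zero. By ($*$), at most $2eD$ lines of $\cL_0$ are solutions of $G'$. On each of the others, $G'$ restricts to a non-zero polynomial in $x^Q$, which has at most $D/Q\le\kappa/(2\Lambda)$ distinct zeros. So $\cL_0$ has $\gtrapprox W\kappa$ incidences with points $c\in\cC$ at which $G'(c,z)$ is a non-zero polynomial in $z$. One such $c$ lies on $\gtrapprox\mu$ lines of $\cL_0$. Their slopes belong to $\F_q$ and satisfy
$$G_1(c,z)+z^QG_2(c,z)=0.$$
As there are more than $e$ slopes, $G_2(c,z)$ is a non-zero polynomial. Apply Lemma \ref{frob} with $\varphi=-G_1(c,z)/G_2(c,z)$ and $k=\lceil2/\epsilon\rceil$. The first alternative contradicts (\ref{sizes}). Thus
$$\mu\lessapprox p^{\gcd(a-i,n)},\qquad p^i\le e,\qquad0<a-i<n.$$
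If the subfield of order $p^{\gcd(a-i,n)}$ has index at least $3$, then $\mu\lessapprox r$. Otherwise $a-i=n/2$, so $q$ is a square and $s\le Q\le es$.

\subsection{The subfield of index two}
In the remaining case, let $\cC_0$ consist of the points at infinity and the points $c\in\F_q^2$ for which $G(c,z)$ vanishes identically in $z$. Any other point lies on at most $e$ solutions of $G$, which is (B2).

We have $\kappa\approx D\ge Q\ge s$, and we claim that also $\kappa\lessapprox s$. By (B2) and (\ref{sizes}), some $\ell\in\cL_0$ contains $\gtrapprox\kappa$ points of $\cC\cap\cC_0$. Since $G$ is irreducible and involves $z$, some coefficient of $G\in K[x,y][z]$ does not vanish on $\ell$. By (\ref{shape}), its restriction to $\ell$ has the form $\Phi(x,x^s)$, where $\Phi(X,X')\ne0$ has degree at most $e$ in $X$ and at most $D/s$ in $X'$. It vanishes at $\gtrapprox\kappa$ elements $x\in\F_q$.

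Let $\Phi^*$ be obtained from $\Phi$ by exchanging the variables and raising the coefficients to the power $s$. Since $x^q=x$, each of our points $(x,x^s)$ is a zero of both $\Phi$ and $\Phi^*$. Their greatest common divisor has degree at most $e<s$ in each variable, so it accounts for at most $e(s+1)$ values of $x$. By B\'ezout's theorem there are at most $(e+D/s)^2$ other values. Thus $\kappa\lessapprox s+\kappa^2/q$, and (\ref{sizes}) gives the claim.

Now $\kappa\approx s$ and $\mu\approx W/s$, which gives $W\gtrapprox s$ and (B1). By (\ref{solutions}), $G$ has $\lessapprox q$ solutions. On any other non-vertical affine line, $G$ restricts to a non-zero polynomial in $x^Q$. Such a line contains at most $D/Q+1\lessapprox1$ points of $\cC_0$. This is (B3), so (\ref{dich}) and Lemma \ref{beck} are proved.

\section{Proof of Lemma \ref{beckfixed}: tangent spaces over the prime field}

Here $n$ is fixed, so $p$ exceeds any fixed power of $\log q$. We keep $\cC,\cL_1,\mu,\kappa,\Lambda$ from Section \ref{interp}. We shall find a proper subfield $\F_\rho$ and an integer $j$ such that
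\begin{equation}\label{power}
\mu\lessapprox\rho,\qquad\kappa\approx\rho^j.
\end{equation}
This implies the lemma. Indeed, if $\F_\rho$ has index $m\ge3$, then $\kappa\le4q^{3/4-\epsilon}$ gives $j<3m/4$. Hence
$$W\lessapprox\rho^{j+1}\le q^{\lceil3m/4\rceil/m}\le q^\beta.$$
If $\rho=s$, then $j=1$ by (\ref{sizes}). By (\ref{dich}), either $\cL$ is of Baer type or $W\lessapprox rs$. Finally $rs\le q^\beta$, because $r\le q^{1/4}$ unless $3\mid n$, in which case $\beta=1$.

To prove (\ref{power}) we construct an $\F_p$-subspace of $\F_q^2$ with about $\kappa$ directions. A \emph{direction} of such a subspace $U$ is an $\F_q$-line through the origin which meets $U\setminus\{0\}$. Its \emph{weight} is the number of its points in $U$.

\subsection{Construction of the subspace}
For $0\le i<n$ put $d_i=\min\{p,D/p^i\}/(4n)$. Consider the polynomials in variables $(x_i,y_i)_{0\le i<n}$ which have degree at most $d_i$ in $(x_i,y_i)$. The substitution $x_i=x^{p^i}$, $y_i=y^{p^i}$ is injective on polynomials of degree less than $p$ in each variable. It maps our space onto a space $\mathcal P_D$ of dimension $\gtrsim D^2$, consisting of polynomials of degree at most $D$. Let $e,D,P$ be given by Section \ref{interp} for this choice, and regard $P$ as a polynomial in $z$ and the $(x_i,y_i)$. By injectivity, the line $y=zx+b$ is a solution exactly when $P$ vanishes identically in $x_0,\dots,x_{n-1}$ after we insert the slope $z$ and put
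\begin{equation}\label{lift}
y_i=z^{p^i}x_i+b^{p^i}\qquad(0\le i<n).
\end{equation}

Since $e<p$, a line which is a solution of all the derivatives $\partial_z^kP$ is a solution of every coefficient $P_i$. There are at most $D$ such lines. So, after replacing $P$ by one of these derivatives, we find a family $\cL_2\subset\cL_1$ of $\gtrapprox W$ lines which are solutions of $P$ but not of $\partial_zP$.

Put $L=2n+8ne$. For $c\in\cC$, let $\mathcal I_c$ be the space of $\Psi\in K[z_0,\dots,z_{n-1}]$ of degree at most $e+L$ which vanish at $(z,z^p,\dots,z^{p^{n-1}})$ for every slope $z$ of a line of $\cL_2$ through $c$. For such a slope let
$$V_{c,z}=\Big\{v\in\F_q:\ \sum_iv^{p^i}\,\partial_{z_i}\Psi(z,z^p,\dots,z^{p^{n-1}})=0\ \text{ for all }\Psi\in\mathcal I_c\Big\}.$$
A basis of $\F_q$ over $\F_p$ gives a linear change of variables after which these points lie in $\F_p^n$. Then $\mathcal I_c$ has a basis defined over $\F_p$, and $V_{c,z}$ is the set of $\F_p$-points of the common kernel of the gradients. If $|V_{c,z}|\le p^g$, the point $z$ therefore lies on a component of dimension at most $g$ of the zero set of $\mathcal I_c$. The degrees of all the components sum to at most $(e+L)^n$, by B\'ezout's inequality. An affine variety of dimension $g$ and degree $\delta$ has at most $\delta p^g$ points in $\F_p^n$. So for each $c$ there are $\lessapprox p^g$ slopes with $|V_{c,z}|\le p^g$.

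Since $|\cL_2|\kappa\gtrapprox|\cC|\mu$, we can now fix a line $\ell\in\cL_2$, with equation $y=zx+b$, containing at least $\kappa/(2\Lambda)$ points $c\in\cC$ for which
\begin{equation}\label{tangent}
|V_{c,z}|\gtrapprox\mu.
\end{equation}
For $(v,v')\in\F_q^2$ define a polynomial in $x_0,\dots,x_{n-1}$ by
$$f_{v,v'}=v\,\partial_zP+\sum_i\big(v^{p^i}x_i+v'^{\,p^i}\big)\,\partial_{y_i}P,$$
where the derivatives are evaluated on (\ref{lift}). These polynomials have degree at most $d_i$ in $x_i$, and they span a $K$-space $\mathcal W$ of dimension at most $2n$. The map $(v,v')\mapsto f_{v,v'}$ is $\F_p$-linear. Let $U$ be its kernel.

\emph{$U$ has at most $D+1$ directions.} Suppose that $(v,-xv)\in U$ with $v\ne0$. Evaluating $f_{v,-xv}$ at $x_i=x^{p^i}$ shows that $x$ is a zero of the restriction of $\partial_zP$ to $\ell$. This restriction is a non-zero polynomial of degree at most $D$.

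\emph{$U$ has $\gtrapprox\kappa$ directions of weight $\gtrapprox\mu$.} Let $c=(c_1,c_2)\in\cC\cap\ell$. In $P$ replace the slope by $z_0$, and put
$$x_i=c_1^{p^i}+u_i,\qquad y_i=c_2^{p^i}+z_iu_i.$$
The coefficient of each monomial of degree at most $L$ in the $u_i$ belongs to $\mathcal I_c$. Apply $\sum v^{p^i}\partial_{z_i}$ with $v\in V_{c,z}$, and set $z_i=z^{p^i}$. We find that $f_{v,-c_1v}$ vanishes to order greater than $L$ at the point $(c_1^{p^i})_i$.

A basis $f_1,\dots,f_k$ of $\mathcal W$ has degree less than $p$ in each variable. It is thus linearly independent over $K(x_0^p,\dots,x_{n-1}^p)$, the field of constants of the partial derivatives. By the Wronskian criterion (\cite[Chapter II, \S1]{K}), some determinant $\det(\partial^{\gamma_i}f_j)$, with all $|\gamma_i|<k$, is non-zero. Its degree in $x_i$ is at most $2nd_i<p$. So the substitution $x_i=x^{p^i}$ turns it into a non-zero polynomial in $x$ of degree at most $2nD$. If $f_{v,-c_1v}\ne0$ for some $v\in V_{c,z}$, this polynomial vanishes to order at least $L-2n=8ne$ at $c_1$. By (\ref{eD}), this happens for at most $D/(4e)<\kappa/(4\Lambda)$ points $c$. For each of the other points in (\ref{tangent}), $U$ contains $(v,-c_1v)$ for all $v\in V_{c,z}$. This proves the assertion.

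\subsection{The directions of a subspace}
The last step is closely related to work of Csajb\'ok, Marino and Pepe on linear sets (\cite{CMP}). Let $p^g$ be the smallest weight of a direction of $U$, attained at $\F_q\xi_0$ with $\xi_0\in U$. Write $|U|=p^{g+h}$. For $\xi\in U$ consider the $\F_p$-linear map
$$M_\xi:\F_q\to\F_q^2/U,\qquad\lambda\mapsto\lambda\xi.$$
Its rank is at most $n-g$, with equality at $\xi_0$. By the Schwartz--Zippel lemma applied to a minor, equality holds for all but a proportion $n/p$ of the $\xi\in U$. So the number of directions of weight $p^g$ is comparable to $p^h$, and there are $\lesssim p^{h-2}$ other directions. Comparing with the two properties of $U$, we obtain
$$\kappa\approx p^h,\qquad\mu\lessapprox p^g.$$
By (\ref{sizes}), $0<h<n$.

For $\xi\in U$, the minors of size $n-g+1$ of $M_{\xi_0}+\tau M_\xi$ vanish for every $\tau\in\F_p$. Since $p$ is large, they vanish identically in $\tau$. Their linear terms show that $M_\xi$ maps the kernel of $M_{\xi_0}$ into the image of $M_{\xi_0}$. In other words,
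$$\lambda U\subset U+\F_q\xi_0\qquad\text{whenever }\lambda\xi_0\in U.$$
Let $\overline U$ be the image of $U$ in $\F_q^2/\F_q\xi_0$, so that $|\overline U|=p^h$. The set of $\lambda\in\F_q$ with $\lambda\overline U\subset\overline U$ is a subfield $\F_\rho$, and we have just seen that $\rho\ge p^g$. As $\overline U$ is a vector space over $\F_\rho$, the number $p^h$ is a power of $\rho$, and so $\rho<q$. This proves (\ref{power}) and completes the proof of Lemma \ref{beckfixed}.

\end{document}
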